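\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand\M{\mathcal M}
\newcommand\N{\mathcal N}
\newcommand\C{\mathcal C}
\newcommand\cO{\mathcal O}
\newcommand\A{\mathbb A}
\newcommand\tA{\widetilde{\mathbb A}}
\newcommand\tM{\widetilde{\mathcal M}}
\newcommand\XX{\mathbb X^\vee}
\newcommand\GG{\mathbb G}
\newcommand\TT{\mathbb T}
\newcommand\fg{\mathfrak g}
\newcommand\ft{\mathfrak t}
\newcommand\fc{\mathfrak c}
\newcommand\fl{\mathfrak l}
\newcommand\fj{\mathfrak j}
\newcommand\pH{{}^p\mathrm H}
\newcommand\rH{\mathrm H}
\newcommand\el{\mathrm{ell}}
\newcommand\rs{\mathrm{rs}}
\newcommand\reg{\mathrm{reg}}
\DeclareMathOperator\ad{ad}
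\DeclareMathOperator\Bun{Bun}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\codim{codim}

\begin{document}
\title{The Hitchin fibration and endoscopy\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ngô showed that, over the elliptic locus and in characteristic prime to the order of the Weyl group, the $\kappa$-part of the cohomology of the Hitchin fibration is supported on the Hitchin bases of endoscopic groups. We identify this part with the stable cohomology of the endoscopic groups in every characteristic, by an isomorphism compatible with Frobenius. In tame characteristic we prove Ngô's conjecture that the endoscopic bases are exactly the supports of the simple constituents. We also extend the bound on the support to the entire stack of Hitchin pairs, over the entire base, for an arbitrary line bundle.
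\end{abstract}

\bigskip
This article strengthens the main theorem of Ngô's paper \cite{N1}, which locates the endoscopic part of the cohomology of the Hitchin fibration.

Let $X$ be a smooth projective curve of genus $g$ over a finite field of characteristic $p$. Let $L$ be a line bundle on $X$, let $G$ be a reductive group scheme over $X$ with Weyl group $W$, and let $f:\M\to\A$ be the Hitchin fibration. Suppose that $\deg L>2g-2$ and $p\nmid|W|$. Over the elliptic locus, the perverse cohomology sheaves of $f_*\overline{\mathbb Q}_\ell$ split into parts indexed by classes of elements $\kappa$ of the dual torus. Theorem 10.4 of \cite{N1} says that the $\kappa$-part vanishes outside the images of the bases $\A_H$, where $H$ runs through the unramified endoscopic groups attached to $\kappa$.

Ngô later proved the geometric stabilization theorem \cite[\S6.4]{N2}. For $G$ quasi-split and $L$ a square, it identifies the $\kappa$-part with the stable part for the groups $H$, up to semisimplification. Groechenig, Wyss and Ziegler gave a second proof \cite{GWZ}. Both proofs exclude the primes dividing $|W|$. In the introduction of \cite{N2}, Ngô also conjectured that the support of every simple constituent is the whole image of some $\A_H$. He reduced this to a codimension estimate, $\delta$-regularity, which he obtained only in part in characteristic $p$. For linear groups see \cite{CL2,Ch}.

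Outside the elliptic locus, one usually imposes a stability condition. Chaudouard--Laumon \cite{CL1} and Halleck-Dubé \cite{HD} treat the generically regular semisimple locus in this way. The whole base is treated in \cite{CL2,dC,MS} for $\mathrm{GL}(n)$ and $\mathrm{SL}(n)$, and \cite{dCFFM} gives the general shape of the decomposition theorem for split groups in characteristic zero. For the full stack, Yun's results \cite{Y2} cover the generically regular semisimple locus.

We prove three results. The first two concern the elliptic locus, and hold for every $G$ and every $L$ of degree $>2g-2$.

The first is that \emph{geometric stabilization holds in every characteristic, without semisimplification} (Theorem \ref{thm:stab}). On the usual étale cover of the base, the part of the $\kappa$-summand lying on the image of $\nu:\A_H\to\A$ is given by an isomorphism over the finite field
$$
\pH^n(f_*\overline{\mathbb Q}_\ell)_{\kappa,H}\;\simeq\;
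\nu_*\,\pH^{n-2r}(f_{H,*}\overline{\mathbb Q}_\ell)_{1}(-r)\otimes\varepsilon .
$$
Here $r=\frac12(\dim G-\dim H)\deg L$, and $\varepsilon$ is a character of finite order of the Galois group of the finite field. It is trivial if $G$ is quasi-split and $L$ is a square. Bad primes, torsion primes and wildly ramified cameral covers are all allowed.

The second is that \emph{Ngô's support conjecture holds whenever $p\nmid|W'|$} (Theorem \ref{thm:conj}). Here $W'=W\rtimes\Theta$, and $\Theta$ is the group of outer automorphisms by which $G$ is twisted. The proof does not go through $\delta$-regularity.

The third is that \emph{Theorem 10.4 of \cite{N1} holds over the whole base, for the whole stack $\M$, and for every $L$} (Theorem \ref{thm:whole}). The $\kappa$-part is then a localization for an algebra of Hecke operators. The statement holds for all $p$, up to a purely inseparable cover of $X$. That cover can occur only if $p$ divides $|W|$ and the cameral cover is not generically étale.

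Our methods draw on several earlier ideas. For the third result we use the affine Weyl group action of Lusztig \cite{Lu} and Yun \cite{Y1}. We let the point of modification move on the curve, as in \cite{Y2}, and we pass to a group with connected centre, as in the argument of Kottwitz used in \cite[\S10]{N1}.

For the second, we show that the tangent space of a support is the space of sections of a conductor sheaf. One inclusion is the principle behind the higher discriminants of Migliorini and Shende \cite{MiS,dCHM}. The other is, in characteristic zero, a classical computation for plane curves \cite{DH}. That computation breaks down in characteristic $p$, because singular points can move inseparably. The new observation is that the first inclusion forces the second.

For the first result, we determine the perverse sheaves in characteristic zero in the manner of \cite{N2,dCRS}, and then take nearby cycles over the Witt vectors. Nearby cycles were used for families of Hitchin systems in \cite{dCM}. Among other work in small characteristic, Bouthier and Česnavičius extend the product formula \cite{BC}, and Bartling and Ito transfer the fundamental lemma for groups from characteristic zero by means of close local fields \cite{BI}.

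Two questions are not settled here. We do not determine the supports of the simple constituents when $p$ divides $|W'|$. Outside the elliptic locus we locate the $\kappa$-part, but we do not identify it.

\section{Hitchin pairs and endoscopic data}

We set up the objects without any assumption on the characteristic. Up to Lemma \ref{lem:nu}, everything also makes sense over a discrete valuation ring.

Let $k$ be a field of characteristic $p\ge0$, and put $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$. A condition such as $p\nmid|W|$ includes the case $p=0$. Let $X$ be a smooth projective geometrically connected curve of genus $g$, with canonical bundle $\omega$, and let $L$ be a line bundle on $X$.

Let $G$ be a reductive group scheme over $X$. It is a form of a split group $\GG$ with maximal torus $\TT$, Lie algebras $\fg\supset\ft$, Weyl group $W$ and cocharacter lattice $\XX$. Put $\hat T=\Hom(\XX,\Lambda^\times)$. The outer class of $G$ is a homomorphism $\theta$ from $\pi_1(X)$ onto a finite subgroup $\Theta$ of $\mathrm{Out}(\GG)$. Let $X_\Theta\to X$ be the corresponding cover, and put $W'=W\rtimes\Theta$. We fix a point $\infty\in X(k)$ at which $G$ is split, a $k$-point of $X_\Theta$ above it, and a trivialization of $L_\infty$. This is possible after a finite extension of $k$, and it makes $X_\Theta$ geometrically connected.

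Put $\fc=\Spec\mathbb Z[\ft]^W$, and use the same letter for its base changes. For $p\nmid|W|$ this is the usual quotient. The Chevalley morphism $\chi:\fg\to\fc$ is defined over $\mathbb Z$. Indeed, an invariant polynomial on $\fg_{\mathbb Q}$ which is integral on $\ft$ is integral on the Grothendieck alteration $\tilde\fg$, and $\tilde\fg\to\fg$ is surjective in every characteristic.

Let $\ft_L$ be the total space of $\ft\otimes L$ over $X_\Theta$, and let $\fc_L\to X$ be the twist of $\fc$ by $X_\Theta$ and $L$. The morphism $\ft_L\to\fc_L$ is finite, and its geometric fibres are $W'$-orbits. The base $\A$ is the scheme of sections of $\fc_L$. The stack $\M$ classifies pairs $(E,\varphi)$, with $E$ a $G$-torsor and $\varphi\in\rH^0(X,\ad(E)\otimes L)$, and $\chi$ induces $f:\M\to\A$. The cameral cover of $a\in\A$ is $\widetilde X_a=a^*\ft_L$.

Let $\ft^\rs\subset\ft$ be the open subset where no $d\alpha$ vanishes and $W$ acts freely. It is non-empty if $p\ne2$. For $p\nmid|W|$ the second condition follows from the first. Let $\fc^\rs$ be its image, put $U_a=a^{-1}(\fc_L^\rs)$, and let $\A^\heartsuit$ be the locus where $U_a\neq\emptyset$. Over $U_a$ the cameral cover is a $W'$-torsor, which twists $\TT$ into a torus $J_a$.

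\begin{lemma}\label{lem:gerbe}
Over $U_a$, the Hitchin pairs with characteristic $a$ form a gerbe banded by $J_a$.
\end{lemma}

\begin{proof}
We must show that $\GG/\TT\times\ft^\rs\to\fg\times_\fc\ft^\rs$ is an isomorphism. It is étale because no $d\alpha$ vanishes. Every element of $\fg$ is conjugate into the Borel subalgebra, and an element of that subalgebra with component $t\in\ft^\rs$ is conjugate to $t$. By the Bruhat decomposition, the centralizer of $t$ is $\TT$. So the morphism is bijective on geometric points.
\end{proof}

Let $\tA$ be the étale $\A$-scheme of pairs $(a,t)$, where $t\in\ft^\rs$ lies above $a(\infty)$, and put $\tM=\M\times_\A\tA$. We usually write $a$ for $(a,t)$. The point $t$ splits $J_a$ on the formal disc at $\infty$. Hence $\lambda\in\XX$ defines a $J_a$-torsor $\lambda(\infty)$, trivial away from $\infty$. Twisting by these torsors gives an action of $\XX$ on $\tM$ over $\tA$.

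A geometric point $a$ of $\tA$ has a monodromy homomorphism $\pi_1(U_a,\infty)\to W'$, with image $\Sigma_a$. It is \emph{elliptic} if $(\XX)^{\Sigma_a}=0$. The condition $w\in\Sigma_a$ says that $t$ and $wt$ lie on the same component of a fibre of a smooth morphism, so it is open \cite[6.1]{N1}. The elliptic points therefore form an open subset $\tA^\el$. As $\infty$ varies over $X(\bar k)$, these schemes cover the elliptic locus $\A^\el$.

For $\kappa\in\hat T$, let $W'_\kappa$ be its stabilizer. Let $W_H\subset W'_\kappa$ be the subgroup generated by the reflections $s_\alpha$ with $\kappa(\alpha^\vee)=1$.

\begin{definition}
An endoscopic datum is a pair $(\kappa,\rho)$, where $\rho:\pi_1(X_{\bar k},\infty)\to W'_\kappa/W_H$ lifts $\theta$. It is defined over $k$ if $\rho$ extends to $\pi_1(X,\infty)$ trivially on the Galois group of $\infty$.
\end{definition}

This is \cite[10.2]{N1}, except that $\kappa$ need not have finite order. The roots with $\kappa(\alpha^\vee)=1$ define a split group with maximal torus $\TT$, and $\rho$ twists it into a quasi-split group scheme $H$. There is a finite morphism $\fc_{H,L}\to\fc_L$, which induces $\nu:\A_H\to\A$. The collection of these morphisms, for all $\rho$, depends only on the $W'$-orbit $[\kappa]$. We define $\tA_H$ using the open set $\ft^\rs$ of $G$, and we put
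$$r=\tfrac12(\dim G-\dim H)\deg L.$$

\begin{lemma}\label{lem:nu}
The morphism $\nu:\tA_H\to\tA$ is finite and injective on geometric points. Its image consists of the points whose monodromy takes values in $W'_\kappa$ and lifts $\rho$. In particular, the images for different $\rho$ are disjoint, and $\nu^{-1}(\tA^\el)=\tA_H^\el$.
\end{lemma}

\begin{proof}
Over $U_a$, a pointed lift of $a$ is a pointed section of a finite étale cover. It is unique, and it exists exactly under the stated condition. A rational section of a finite morphism over a normal scheme extends everywhere. Applied to $X$, this extends the lift. Applied to $X$ over a discrete valuation ring, it gives the valuative criterion for the affine morphism $\nu$.
\end{proof}

We shall use the following results of Ngô on the Picard stack $P\to\A$ of torsors under the regular centralizer \cite[\S\S4.3, 4.10, 4.16, 4.17, 6.3]{N2}.

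\begin{proposition}\label{prop:P}
Suppose that $p\nmid|W'|$ and $\deg L>2g-2$.
\begin{enumerate}
\item $P$ is smooth over $\A$, of some relative dimension $d$, and acts on $\M$. Over $\A^\heartsuit$, the locus $\M^\reg$ of everywhere regular pairs is a $P$-torsor and is dense in each fibre.
\item Over $\tA$, the lattice $\XX$ acts through $P$ and surjects onto each $\pi_0(P_a)$. A character $\kappa$ factors through $\pi_0(P_a)$ if and only if $a\in\nu(\tA_H)$ for some datum $(\kappa,\rho)$.
\item $\nu:\tA_H\to\tA$ is a closed immersion. Over $\tA_H$ there is a canonical surjection $P\to P_H$ with affine kernel of dimension $r$.
\end{enumerate}
\end{proposition}

In \cite{N2}, $G$ is quasi-split and $L$ is a square, so that $\M^\reg$ has the Kostant section. These statements, and Proposition \ref{prop:free} below, are étale local on the base and need only local sections. Local sections always exist over $\A^\heartsuit$. Indeed, $\M^\reg\to\A^\heartsuit$ is smooth, and it is surjective because $\rH^2$ of the regular centralizer vanishes by Tsen's theorem.

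\section{Hecke operators}

In this section and the next, $k$ is algebraically closed, and $p$ and $L$ are arbitrary. The stacks are only locally of finite type. Their cohomology with compact support is the inductive limit over quasi-compact open substacks. We recall the construction of \cite{Lu,Y1}, which does not use any condition on $a$, in the form that we need.

\begin{lemma}\label{lem:springer}
Let $\fl$ be the Lie algebra of a reductive group with Weyl group $W_\fl$ and Cartan subalgebra $\ft$. Let $\sigma:\tilde\fl\to\fl\times\ft$ be given by the Grothendieck alteration. Then $\sigma_*\Lambda$ is a shifted perverse sheaf with a $W_\fl$-equivariant structure, compatible with passage to standard Levi subgroups. The invariants of its direct image on $\fl$ are $\Lambda$.
\end{lemma}

\begin{proof}
In characteristic zero this is Springer theory: $\sigma_*\Lambda$ is the intersection complex of the image of $\sigma$. In characteristic $p$, work over the Witt vectors. There $\tilde\fl$ is smooth and $\sigma$ is proper, so the complex on the special fibre is the complex of nearby cycles of the one on the generic fibre. All the assertions pass to nearby cycles.
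\end{proof}

Choose a Borel subgroup of $G$ over $X$; one exists generically by Steinberg's theorem, and it extends. Let $T$ be its torus quotient and $Z_G$ the centre of $G$. Put
$$G_1=(G\times T)/Z_G,\qquad C=G_1/G=T/Z_G .$$
The centre of $G_1$ is the torus $T$. The cocharacter lattice of $C$ has a basis permuted by $\Theta$, so $\Bun_C$ is the Picard stack of a finite étale cover of $X$. Let $\XX_1\supset\XX$ be the cocharacter lattice of $G_1$, and $\hat T_1\to\hat T$ the dual surjection. Let $\N$ be the stack of $G_1$-torsors with a Higgs field taking values in $\mathrm{Lie}(G)\otimes L$. It maps to $\A$. It also has a morphism $\det:\N\to\Bun_C$, whose fibre over the trivial torsor is $\M$.

Let $I$ be a set of simple affine reflections generating a finite group $W_I$. Let $\N_I$ classify a point $x\in X_\Theta$ together with an object of the same kind with parahoric level structure of type $I$ at the image of $x$. The Higgs field is required to lie in the parahoric Lie algebra. Its reduction at $x$ lies in the Lie algebra $\fl_I$ of the reductive quotient, and is well defined up to conjugation and scaling. The projection $\N_\emptyset\to\N_I$ is a base change of $\tilde\fl_I\to\fl_I$. For $I=\emptyset$ the reduction is a point of the universal cameral cover $\widetilde X\subset\A\times\ft_L$. We obtain
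$$h:\N_\emptyset\longrightarrow\widetilde X\times\Bun_C .$$

By Lemma \ref{lem:springer} and base change, $h_!\Lambda$ is $W_I$-equivariant for each $I$. Every Coxeter relation lies in some $W_I$, so these structures define an action of the affine Weyl group. The elements of length zero in $\XX_1\rtimes W$ normalize the Iwahori subgroup. They therefore act on $\N_\emptyset$ and permute the projections to the $\N_I$, and so does $\Theta$. Altogether, $h_!\Lambda$ is equivariant under $\XX_1\rtimes W'$. Here $W'$ acts on $\widetilde X$, and $\lambda\in\XX_1$ translates $\Bun_C$ by the $C$-torsor $\lambda(x)$. This torsor is trivial for $\lambda\in\XX$.

Push forward to $\A\times X\times\Bun_C$ and take $W'$-invariants. By the last assertion of Lemma \ref{lem:springer}, the result is the pullback of the direct image of $\Lambda$ along $\N\to\A\times\Bun_C$. Hence each point of $X$ gives an action of
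$$R=\Lambda[\XX]^{W'}=\cO(\hat T/W')$$
on this direct image, and in particular on $f_!\Lambda$. Since $X$ is connected, the action on the ordinary or perverse cohomology sheaves does not depend on the point.

\begin{definition}
The $[\kappa]$-part of a cohomology sheaf of $f_!\Lambda$ is its localization at the maximal ideal $[\kappa]$ of $R$.
\end{definition}

Where $a(x)\in\fc^\rs$, the projections $\N_\emptyset\to\N_I$ are $W_I$-torsors, and the lattice acts by the modifications of \S1. These are the modifications of \cite[6.8]{N1}. So over $\A^\el$ we recover the $[\kappa]$-decomposition of \cite{N1}.

The lattice $\XX_1$ does not act on the cohomology of $\M_a$. To use it, we twist by a multiplicative rank one local system $\xi$ of finite order on $\Bun_C$. Fix $a\in\A(k)$, and put $V_\xi=\rH^*_c(\N_a,\det^*\xi)$.

\begin{proposition}\label{prop:hecke}
There are a connected étale Galois cover $\hat X\to X$ dominating $X_\Theta$, with group $\Pi$, an action of $\hat W=W\rtimes\Pi$ on $\hat T_1$, and a sheaf $\mathcal F$ on $\hat X_a=\widetilde X_a\times_{X_\Theta}\hat X$, with the following properties.
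\begin{enumerate}
\item $\hat W$ acts on $\hat T_1$ by automorphisms composed with translations. The action is the usual one on $W$, and it lifts the action of $W'$ on $\hat T$.
\item $\mathcal F$ is a $\hat W$-equivariant sheaf of $\Lambda[\XX_1]$-modules.
\item There is an equivariant $R$-linear map to $\mathcal F$ from the constant sheaf $V_\xi$, on which $\hat W$ acts trivially. At each point $y$ it identifies $V_\xi$ with the invariants of $\mathcal F_y$ under the stabilizer of $y$ in $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\xi_\lambda$ be the pullback of $\xi$ along the map $X_\Theta\to\Bun_C$, $x\mapsto\lambda(x)$. It depends multiplicatively on the class of $\lambda$ in $\XX_1/\XX$. Choose $\hat X$ on which these local systems are trivial, and choose the trivializations multiplicatively.

Let $\mathcal F$ be the sum of the cohomology sheaves of the direct image with compact support of $h_!\Lambda\otimes\xi$ on $\widetilde X_a$, pulled back to $\hat X_a$. Translation by $\lambda(x)$ multiplies $\xi$ by $\xi_\lambda$, so $\XX_1\rtimes W$ acts on $\mathcal F$. An element $\gamma\in\Pi$ changes the trivializations by a character of $\XX_1/\XX$. Thus it conjugates the operator $\lambda$ into $\theta(\gamma)\lambda$ times a scalar which is multiplicative in $\lambda$ and trivial on $\XX$. This gives 1 and 2. Assertion 3 is the last statement of Lemma \ref{lem:springer} for $\fl=\fg$, read on stalks.
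\end{proof}

\section{The support over the whole base}

We now extend Theorem 10.4 of \cite{N1}. The cameral cover may be non-reduced, and then it no longer determines $\rho$. The local system $\xi$ supplies the missing information.

\begin{theorem}\label{thm:whole}
Let $G$, $L$ and $p$ be arbitrary. Let $a\in\A(k)$ and $\kappa\in\hat T$ satisfy $\rH^*_c(\M_a,\Lambda)_{[\kappa]}\ne0$. Then there are an endoscopic datum $(\kappa,\rho)$ and a finite purely inseparable cover $X'\to X$ over which $a$ lifts to $\fc_{H,L}$. If $p\nmid|W|$, or if $a\in\A^\heartsuit$, one can take $X'=X$, so that $a\in\nu(\A_H)$.
\end{theorem}

\begin{proof}
We first pass to some $V_\xi$. Choose a homomorphism from $C$ to the centre $T$ of $G_1$ whose composite with $T\to C$ is multiplication by an integer $n>0$. Twisting by central torsors identifies the base change of $\N_a\to\Bun_C$ along $[n]:\Bun_C^0\to\Bun_C^0$ with $\M_a\times\Bun_C^0$. This identification commutes with the Hecke operators. Moreover, $[n]_!\Lambda$ is a finite sum of multiplicative local systems of finite order, and each of them extends to $\Bun_C$. By the projection formula, the $R$-module $\rH_c^*(\M_a)\otimes\rH_c^*(\Bun_C^0)$ is a direct summand of a finite sum of modules $V_\xi$. So $(V_\xi)_{[\kappa]}\ne0$ for some $\xi$.

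Apply Proposition \ref{prop:hecke} to this $\xi$. Let $Y$ be an irreducible component of $\hat X_a$, with its reduced structure. Let $\Gamma\subset\hat W$ be its stabilizer, and let $W_0\subset W$ be the subgroup fixing it pointwise. Since $\hat X$ is connected and $W$ is transitive on the fibres of $\hat X_a\to\hat X$, the group $\Gamma$ surjects onto $\Pi$.

On a dense open subset of $Y$, the sheaf $\mathcal F^{W_0}$ is the constant sheaf $V_\xi$. The algebra $S=\Lambda[\XX_1]^{W_0}$ acts on it. An endomorphism of a constant sheaf on a connected scheme is constant, so $S$ acts on $V_\xi$, extending the action of $R$. By equivariance, $s$ and $\gamma(s)$ act in the same way for all $s\in S$ and $\gamma\in\Gamma$. In other words, $V_\xi$ is a module over the coordinate ring of the fixed scheme $(\hat T_1/W_0)^\Gamma$.

A point $\kappa_1\in\hat T_1$ maps to this fixed scheme exactly when
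\begin{equation}\label{eq:fix}
\Gamma=W_0\,\Gamma_{\kappa_1}.
\end{equation}
The set of such points is a finite union of fixed loci of subgroups of $\Gamma$, hence of cosets of closed subgroups of $\hat T_1$. Its image in $\Spec R$ is therefore closed, and it contains the support of the $R$-module $V_\xi$. After conjugating $\kappa$, we find $\kappa_1$ above $\kappa$ satisfying \eqref{eq:fix}.

The dual group of $G_1$ has simply connected derived group. By Steinberg's connectedness theorem \cite{St}, the stabilizer of $\kappa_1$ in $W$ is generated by the $s_\alpha$ with $\kappa_1(\alpha^\vee)=1$, so it equals $W_H$. By \eqref{eq:fix}, the stabilizer $\hat W_{\kappa_1}$ surjects onto $\Pi$. We obtain a lift of $\theta$,
$$\rho:\ \pi_1(X,\infty)\to\Pi\simeq\hat W_{\kappa_1}/W_H\to W'_\kappa/W_H .$$
For the corresponding group $H$, the natural morphism $Y\to\fc_{H,L}$ is invariant under $\Gamma_{\kappa_1}$. By \eqref{eq:fix} it is invariant under $\Gamma$.

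Let $X'$ be the smooth projective curve with function field $k(Y)^\Gamma$. We have lifted $a$ at the generic point of $X'$, and the lift extends because $\fc_{H,L}\to\fc_L$ is finite. Since $\Gamma$ is transitive on the geometric generic fibre of $Y\to X$, the cover $X'\to X$ is purely inseparable.

If $a\in\A^\heartsuit$, then $Y\to X$ is generically étale. If $p\nmid|W|$, then $\hat X_a\to\hat X$ is flat of degree $|W|$ and $W$ permutes its components transitively, so the degree of $Y\to\hat X$ divides $|W|$. In both cases $Y\to X$ is separable, and $X'=X$.
\end{proof}

In the presence of a Kostant section, the bound is attained.

\begin{proposition}
Suppose that $p\nmid|W'|$, that $G$ is quasi-split, and that $L$ is a square of degree $\ge2g$. Then $\rH_c^{2d}(\M_a,\Lambda)_{[\kappa]}\ne0$ for every datum $(\kappa,\rho)$ and every $a\in\nu(\A_H)$.
\end{proposition}

\begin{proof}
The Kostant section \cite[2.5]{N1} embeds the neutral component $P^0$ as an open substack of $\M$. It is smooth over $\A$ with connected fibres, so it defines a section $e$ of $\mathrm R^{2d}f_!\Lambda(d)$. If the localization at $a$ vanishes, some $s\in R$ with $s(\kappa)\ne0$ kills $e$ on a neighbourhood of $a$.

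The scheme $\A_H$ is an affine space, and evaluation at $\infty$ is surjective because $\deg L\ge2g$. So this neighbourhood contains a point $b$ coming from $\tA_H$. By Proposition \ref{prop:P}, the stalk at $b$ is $\Lambda[\pi_0(P_b)]$, the element $e_b$ is its unit, and $\kappa$ is a character of this algebra. Hence $s(\kappa)=0$, a contradiction.
\end{proof}

\section{Smoothness and properness}

From now on $\deg L>2g-2$. In this section the base is a field or a discrete valuation ring, of any characteristic. Over a field of large characteristic the two propositions are known \cite{Fa,N1,N2}. We give proofs which use neither an invariant bilinear form nor the regular centralizer.

Let $a$ be a geometric point of $\tA$. Let $\pi:Y_a\to X$ be the normalization of the pointed component of the cameral cover. It is Galois with group $\Sigma_a$, and it carries a tautological section $s$ of $\ft\otimes\pi^*L$. Put
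$$\fj_a=(\ft^*\otimes\pi_*\cO_{Y_a})^{\Sigma_a}.$$

\begin{lemma}\label{lem:borel}
For $(E,\varphi)\in\M_a$, the kernel of the coadjoint action of $\varphi$ on $\ad(E)^*$ is naturally a subsheaf of $\fj_a$, with the same generic fibre.
\end{lemma}

\begin{proof}
At the generic point of $Y_a$ we have $\varphi=s\in\ft^\rs$, by Lemma \ref{lem:gerbe}. The kernel there consists of the linear forms vanishing on the root spaces, so it is $\ft^*$. Choose a Borel subgroup containing the centralizer of $\varphi$ at this point. It extends over $Y_a$, since the flag variety is proper. A local section of the kernel vanishes on the nilradical $\mathfrak n$ generically, hence everywhere. It therefore defines a regular linear form on $\mathfrak b/\mathfrak n=\ft\otimes\cO_{Y_a}$.
\end{proof}

\begin{proposition}\label{prop:smooth}
The stack $\tM$ is smooth over the base.
\end{proposition}

\begin{proof}
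The obstructions lie in the second hypercohomology of the complex $\ad(E)\to\ad(E)\otimes L$ \cite{BR}. By Serre duality and Lemma \ref{lem:borel}, the dual of this group embeds in
$$\rH^0(X,\fj_a\otimes\omega\otimes L^{-1})\subset\ft^*\otimes\rH^0(Y_a,\pi^*(\omega\otimes L^{-1}))=0.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:proper}
The morphism $f:\tM^\el\to\tA^\el$ is proper, with finite diagonal.
\end{proposition}

\begin{proof}
We first show that it is \emph{of finite type}. Let $(E,\varphi)$ lie above an elliptic geometric point $a$. Each Borel subgroup $B$ containing $\TT$ at the generic point of $Y_a$ extends over $Y_a$. The degrees of the line bundles attached to the roots define a coweight $d_B$ of the adjoint group, and $\sigma(d_B)=d_{\sigma B}$ for $\sigma\in\Sigma_a$.

Let $B$ and $B'$ be adjacent along a root $\alpha$. They are two sections of a $\mathbb P^1$-bundle over $Y_a$, and $d_B-d_{B'}=\pm m\alpha^\vee$, where $m$ is their intersection number. The Higgs field induces a vertical vector field vanishing on both sections. Locally it has the form $u(z-z_1)(z-z_2)\partial_z$, so that $d\alpha(s)=\pm u(z_1-z_2)$. As $d\alpha(s)$ is a non-zero section of $\pi^*L$, we get $0\le m\le\deg\pi^*L$.

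All the differences $d_B-\sigma(d_B)$ are thus uniformly bounded. Ellipticity gives $\sum_\sigma\sigma(d_B)=0$, so $d_B$ is bounded. Hence $\pi^*\ad(E)$ is filtered by line bundles of bounded degree, and the vector bundles $\ad(E)$ form a bounded family. The torus $G/G^{\rm der}$ has no invariant cocharacter, so its stack of torsors is of finite type. Finally, $G\to\mathrm{GL}(\mathrm{Lie}\,G)\times G/G^{\rm der}$ has finite kernel, so it induces a morphism of finite type on stacks of torsors. The claim follows.

For the valuative criteria, let $O$ be a discrete valuation ring with algebraically closed residue field and fraction field $F$, and let $a\in\tA^\el(O)$. The generic point $\zeta$ of the special fibre of $X_O$ lies in $U_a$. Let $\cO$ be the completed local ring at $\zeta$, and $\mathcal K$ its fraction field. The torus $J_a$ over $\cO$ is split by an unramified extension. Its Galois group $\Sigma$ is the monodromy group of the closed point, so $(\XX)^\Sigma=0$.

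We show \emph{separatedness}. Take two pairs over $X_O$ and an isomorphism between them over $X_F$. Their isomorphisms over $\cO$ form a $J_a$-torsor. The given $\mathcal K$-point of this torsor has a valuation in $(\XX)^\Sigma=0$, so it extends over $\zeta$. The scheme of isomorphisms is affine over the normal surface $X_O$, so the isomorphism extends everywhere. The diagonal is therefore proper and affine, hence finite.

We show \emph{existence of extensions}. The residue field $k(\zeta)$ is $C_1$, so $\rH^i(k(\zeta),J_a)=0$ for $i=1,2$. By Lemma \ref{lem:gerbe} and Hensel's lemma, there is a pair with characteristic $a$ over $\cO$. A given pair over $X_F$ differs from it by a class in $\rH^1(\mathcal K,J_a)$. The valuation embeds this group in $\rH^1(\Sigma,\XX)$. An extension of $O$ with ramification index $|\Sigma|$ multiplies the image by $|\Sigma|$, and so kills the class. After such an extension we can glue, and the pair extends to the complement of finitely many closed points of $X_O$. The torsor extends across these points by \cite[Th.~6.13]{CS}, and the Higgs field extends by normality.
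\end{proof}

\section{The tangent space of a support}

In this section $k$ is algebraically closed and $p\nmid|W'|$. If $g=0$ and $\deg L\le0$, a non-trivial $G$ has no elliptic points, so we assume $\deg L\ge1$. Put $K=f_*\Lambda$ on $\tA^\el$. By \S4 and the decomposition theorem \cite{BBD}, $K$ is a sum of shifted simple perverse sheaves. We call their supports the \emph{supports of $K$}.

The tangent space of $\tA$ at $a$ is $\rH^0(X,\fc_a)$, where $\fc_a=a^*T_{\fc_L/X}$. Pulling back differential forms along $\ft\to\fc$ gives an inclusion $\fc_a^*\otimes L\subset\fj_a$. Dually, we obtain the \emph{conductor}
$$\C_a=\fj_a^*\otimes L\ \subset\ \fc_a .$$
Rational sections of $\fc_a$ are equivariant rational sections of $\ft\otimes\pi^*L$ on $Y_a$. Normalize valuations so that a uniformizer of $X$ has valuation $1$. As $\pi$ is tame, decomposing $\ft$ under inertia shows that
\begin{equation}\label{eq:cond}
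\C_{a,x}=\{\text{equivariant sections of valuation}>-1\text{ above }x\}.
\end{equation}

Let $\delta_a$ be the length of $\fc_a/\C_a$. The sheaves $\fc_a^*\otimes L$ and $\fj_a$ are the Lie algebras of the regular centralizer and of its Néron model. So, for elliptic $a$, the number $\delta_a$ is the dimension of the affine part of $P_a^0$ \cite[\S\S3.8, 4.8, 4.9, 4.13]{N2}. The vanishing in the proof of Proposition \ref{prop:smooth} says that $\rH^1(X,\C_a)=0$. Hence $\rH^0(X,\C_a)$ has codimension $\delta_a$ in the tangent space of $\tA$.

\begin{lemma}\label{lem:lower}
If $Z$ is a support of $K$ and $a$ is a smooth geometric point of $Z$, then $\rH^0(X,\C_a)\subset T_aZ$.
\end{lemma}

\begin{proof}
After extending $k$, we may suppose that $a\in Z(k)$. Let $m=(E,\varphi)\in\M_a$, and let $\mathcal Q$ be the cokernel of $\ad(E)\to\ad(E)\otimes L$. The differential of $\chi$ embeds $\overline{\mathcal Q}=\mathcal Q/\text{torsion}$ in $\fc_a$, and $df_m$ is the composite
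$$T_m\M\to\rH^0(X,\mathcal Q)\to\rH^0(X,\overline{\mathcal Q})\subset\rH^0(X,\fc_a).$$
Both arrows are surjective, because $X$ is a curve. By Lemma \ref{lem:borel} we have $\overline{\mathcal Q}{}^*\otimes L\subset\fj_a$, that is, $\C_a\subset\overline{\mathcal Q}$. So the image of $df_m$ contains $\rH^0(X,\C_a)$ for every $m\in\M_a$.

If the lemma fails, there is a function $u$ near $a$ which vanishes on $Z$ and whose differential is non-zero on $\rH^0(X,\C_a)$. Then $u\circ f$ is smooth along $\M_a$. By properness it is smooth above a neighbourhood of $a$, and there the vanishing cycles of $K$ with respect to $u$ are zero. But a non-zero direct summand supported in $u^{-1}(0)$ has non-zero vanishing cycles.
\end{proof}

\begin{proposition}\label{prop:tangent}
Let $Z$ be a support of $K$, with geometric generic point $a$. Then $T_aZ=\rH^0(X,\C_a)$. In particular, $\codim Z=\delta_a$.
\end{proposition}

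\begin{proof}
Let $F$ be a separable closure of $k(Z)$, and $\Omega$ an algebraic closure of $F$. The space $T_aZ$ is $\mathrm{Der}_k(F)\otimes_F\Omega$, a derivation $\partial$ corresponding to the section $\partial a$ of $\fc_a$. Extend $\partial$ to $X_F$ so that it kills the functions on $X$, and then to the normalization of $X_F$ in the cameral cover. In the description above, $\partial a$ is the equivariant rational section $\partial s$.

Let $x$ be a closed point of $X_F$. We also write $x$ for the unique point of $X_\Omega$ above it. By Lemma \ref{lem:lower}, it suffices to prove that $T_aZ$ maps into $\C_{a,x}$. If $x\in U_a$ there is nothing to prove. So assume that $d\alpha(s)$ vanishes at a point $y$ above $x$, for some root $\alpha$. Let $\varpi$ be a uniformizer of $X_F$ at $x$. The ramification is tame and the residue field is separably closed. Hence the henselian local ring at $y$ is $\cO_x^h[\varpi^{1/e}]$, with $p\nmid e$.

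\emph{Suppose that $x$ is $F$-rational.} The derivation $\partial$ preserves $\cO_x^h$, and
$$\partial(\varpi^{1/e})=e^{-1}\varpi^{1/e-1}\,\partial\varpi .$$
Since $\varpi$ remains a uniformizer over $\Omega$, the valuation of $\partial s$ is at least $1/e-1$. We conclude by \eqref{eq:cond}.

\emph{Suppose that $x$ is not $F$-rational.} Then $p>0$. For an étale coordinate $t$ on $X$, we can take $\varpi=t^q-z$, where $q>1$ is a power of $p$ and $z\in F\setminus F^p$. The equation $\partial z=0$ defines a hyperplane $T'\subset T_aZ$. If $\partial z=0$, then $\partial$ kills $\varpi^{1/e}$, so it preserves the local ring at $y$ and its maximal ideal. Thus $\partial s$ is regular at $y$, and $d\alpha(\partial s)$ vanishes there. It follows that $T'$ maps into the submodule
$$\mathcal T=\{v\in\C_{a,x}:\ v\text{ is regular at }y\text{ and }d\alpha(v)(y)=0\}.$$
This submodule is proper. If the inertia at $y$ is trivial, this is because $d\alpha\ne0$. Otherwise inertia acts non-trivially on $\ft$, and $\C_{a,x}$ contains elements of negative valuation.

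We claim that $\C_a$ is generated by its global sections at $x$. The dual of $\rH^1(X_\Omega,\C_a(-x))$ embeds in
$$\ft^*\otimes\rH^0\bigl(Y_a,\pi^*(\omega\otimes L^{-1}(x))\bigr).$$
The line bundle $\omega\otimes L^{-1}(x)$ has degree $\le0$. If its pullback has a non-zero section, then $\deg L=2g-1$, so $g\ge1$, and the pullback is trivial. Taking the norm shows that $\omega\otimes L^{-1}(x)$ is torsion, hence defined over $k$. As $g\ge1$, this forces $x\in X(k)$, which is excluded. The claim follows.

So some $v\in\rH^0(X_\Omega,\C_a)$ does not lie in $\mathcal T$ at $x$. By Lemma \ref{lem:lower}, $v$ belongs to $T_aZ$, and it does not belong to the hyperplane $T'$. Therefore $T_aZ=T'+\Omega v$, and this space maps into $\C_{a,x}$.
\end{proof}

\section{The support conjecture}

In this section $k$ has characteristic zero, or is algebraic over $\mathbb F_p$ with $p\nmid|W'|$. Supports are taken over $\bar k$.

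The action of $\XX$ splits $K$ into finitely many generalized eigencomplexes $K_\kappa$. On perverse cohomology, $\XX$ acts through $\pi_0(P)$ \cite[\S8]{N1}, hence through a finite quotient. So $\pH^n(K_\kappa)$ is the $\kappa$-isotypic part of $\pH^n(K)$. The stable part is $K_1$.

For a support $Z$ of $K_\kappa$, let $\mathcal K_Z^i$ be the $i$-th cohomology sheaf of the sum of the summands with support $Z$, restricted to a small dense open subset of $Z$. Let $V_Z$ be the $\Lambda$-adic Tate module of the abelian quotient of $P^0$ on this open subset. Its rank is $2(d-\delta)$, where $\delta$ is the generic value of $\delta_a$ on $Z$. We use Ngô's freeness theorem \cite[\S7.4]{N2}, which does not assume $\delta$-regularity. It is proved over finite fields, and it carries over to characteristic zero by spreading out; see also \cite[Appendix]{dCRS}.

\begin{proposition}\label{prop:free}
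The cap product for the action of $P$ makes $\bigoplus_i\mathcal K_Z^i$ a graded module over the exterior algebra $\bigwedge V_Z$, with $V_Z$ in degree $-1$. Its geometric stalks are free.
\end{proposition}

Note that $\tA_H$ is smooth, and geometrically connected if it is non-empty. Indeed, $\fc_{H,L}$ is a sum of bundles $\mathcal V_e\otimes L^e$, where $\mathcal V_e$ has finite monodromy. Evaluation at $\infty$ is surjective for $e\ge2$, and the summand $e=1$ is the centre. So $\tA_H$ is an affine bundle over an open subset of a linear subspace of $\ft$.

\begin{theorem}\label{thm:conj}
Let $G$ be a reductive group scheme over $X$. Suppose that $\deg L>2g-2$ and $p\nmid|W'|$. Then the supports of $K_\kappa$ are exactly the non-empty sets $\nu(\tA_H^\el)$ attached to the endoscopic data $(\kappa,\rho)$. In particular, every simple constituent of the stable part has full support.
\end{theorem}

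\begin{proof}
By Proposition \ref{prop:P}, the sheaf $\mathcal H^{2d}(K)(d)$ is étale locally $\Lambda[\pi_0(P)]$. Moreover, $K_\kappa$ is supported on the disjoint union of the $\tA_H^\el$. On each of them,
$$\mathcal H^{2d}(K_\kappa)=\mathcal E(-d),$$
where $\mathcal E$ is the rank one local system associated, through $\kappa$, with the $P$-torsor $\M^\reg$. So each non-empty $\tA_H^\el$ is a support.

Conversely, let $Z$ be a support, of codimension $c$. The fibres have dimension $d$, so $\mathcal K_Z^i=0$ for $i>2d$. Poincaré duality exchanges the degrees $i$ and $2d+2c-i$, and exchanges $\kappa$ with $\kappa^{-1}$. Hence $\mathcal K_Z^i=0$ for $i<2c$. By Proposition \ref{prop:tangent}, $c=\delta$. A free generator of degree $i$ gives a non-zero element of degree $i-2(d-\delta)$, so all the generators have degree $2d$. Thus the cap product is an isomorphism
\begin{equation}\label{eq:string}
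\textstyle\bigwedge^jV_Z\otimes\mathcal K_Z^{2d}\ \xrightarrow{\ \sim\ }\ \mathcal K_Z^{2d-j},
\end{equation}
and $\mathcal K_Z^{2d}\ne0$. So $\mathcal E$ has a non-zero direct summand supported on $Z$. This is possible only if $Z=\tA_H^\el$.
\end{proof}

Letting $\infty$ vary, we find that the supports of the $[\kappa]$-part on $\A^\el$ are the non-empty sets $\nu(\A_H)\cap\A^\el$. This is the form in which the conjecture is stated in \cite{N2}.

The proof also determines the perverse sheaves. Write $K_{\kappa,\rho}$ for the summand of $K_\kappa$ supported on $\nu(\tA_H^\el)$, and $K_{H,1}$ for the stable part for $H$.

\begin{proposition}\label{prop:zero}
Let $k$ have characteristic zero, and let $(\kappa,\rho)$ be defined over $k$. There are a character $\varepsilon$ of finite order of $\Gal(\bar k/k)$ and isomorphisms over $k$
$$\pH^n(K_{\kappa,\rho})\simeq\nu_*\,\pH^{n-2r}(K_{H,1})(-r)\otimes\varepsilon .$$
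If $G$ is quasi-split and $L$ is a square, then $\varepsilon=1$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:conj}, applied to $G$ and to $H$, both sides are intermediate extensions from any dense open subset of $Z=\tA_H^\el$. By Proposition \ref{prop:P}, the groups $P$ and $P_H$ have the same $V_Z$, and $P_H$ has dimension $d-r$. On a small open subset, \eqref{eq:string} gives
$$\textstyle\mathcal H^{2d-j}(K_{\kappa,\rho})=\bigwedge^jV_Z\otimes\mathcal E(-d),\qquad
\mathcal H^{2d-2r-j}(K_{H,1})=\bigwedge^jV_Z(r-d).$$
These isomorphisms are canonical, hence defined over $k$.

It remains to show that $\mathcal E$, which has finite order, is geometrically trivial. As $Z$ is smooth and geometrically connected, it is enough to find a point of $\M^\reg$ over the field $\bar k(Z)$. On the affine curve $X_{\bar k}-\infty$, the cohomology of finite groups vanishes in degree two. So $L$ has a square root there, and the adjoint torsor defining $G$ lifts to the simply connected cover. Over this curve, Hitchin pairs for $G$ are therefore the same as those for its quasi-split form, and the Kostant section provides a regular pair.

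On the formal disc at $\infty$, the characteristic lifts to $\ft^\rs$, which gives a second regular pair. On the punctured disc the two pairs differ by a torsor under a split torus over a field. This torsor is trivial, so they can be glued.

If $G$ is quasi-split and $L$ is a square, the Kostant section trivializes $\mathcal E$ over $k$.
\end{proof}

\section{Stabilization in every characteristic}

We now let $k$ be a finite field, with no condition on $p$. The complex $K=f_*\Lambda$ on $\tA^\el$ is defined as before, and $\XX$ acts on it. For $p=2$ the set $\ft^\rs$ may be empty. There are then no elliptic points, and there is nothing to prove.

\begin{theorem}\label{thm:stab}
Let $k$ be any finite field, let $G$ be a reductive group scheme over $X$, and suppose that $\deg L>2g-2$.
\begin{enumerate}
\item The lattice $\XX$ acts on $\pH^n(K)$ through a finite quotient. Over $\bar k$, the $\kappa$-isotypic part is the direct sum of perverse sheaves $\pH^n(K)_{\kappa,\rho}$, supported on the disjoint closed sets $\nu(\tA_H^\el)$ attached to the data $(\kappa,\rho)$.
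\item For each datum $(\kappa,\rho)$ defined over $k$, there are a character $\varepsilon$ of finite order of $\Gal(\bar k/k)$ and, for all $n$, isomorphisms over $k$
$$\pH^n(K)_{\kappa,\rho}\;\simeq\;\nu_*\,\pH^{n-2r}(K_H)_1(-r)\otimes\varepsilon .$$
If $G$ is quasi-split and $L$ is a square, then $\varepsilon=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $O$ be the ring of Witt vectors of $k$, and $F$ its fraction field. The curve, the point $\infty$ and the line bundle lift to $O$. Finite étale covers lift uniquely. Hence so do the quasi-split form of $G$ and the endoscopic data. The adjoint torsor which defines $G$ lifts too, since coherent $\rH^2$ vanishes on a curve. If $G$ is quasi-split and $L$ is a square, we choose lifts with the same properties.

We obtain $f:\tM^\el\to\tA^\el$ over $O$, with its action of $\XX$. Write $K_F$ for the direct image on the generic fibre, and $\Psi$ for the functor of nearby cycles. By Propositions \ref{prop:smooth} and \ref{prop:proper}, the source is smooth over $O$ and $f$ is proper. Therefore
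$$\Psi(K_F)=K_{\bar k},$$
compatibly with $\XX$ and with the Galois action, and inertia acts trivially. This requires no smoothness or flatness of $\tA$ over $O$. The same holds for $H$. The functor $\Psi$ is exact for the perverse $t$-structure \cite[\S4]{Il}. Hence $\XX$ acts on $\pH^n(K)$ through a finite quotient, and $\Psi$ respects the isotypic parts.

The $\kappa$-part on the geometric generic fibre is a sum indexed by homomorphisms $\rho$ on $\pi_1(X_{\bar F},\infty)$. Some of them need not factor through $\pi_1(X_{\bar k},\infty)$. We claim that these contribute nothing to the nearby cycles.

Suppose that the closure of the support attached to $\rho$ meets the special fibre. Then there are a strictly henselian discrete valuation ring $O'$ dominating $O$ and a point $a\in\tA(O')$ whose generic point lies in that support. The scheme $U_a$ is normal and has the section $\infty$, so the fundamental group of its geometric generic fibre surjects onto $\pi_1(U_a,\infty)$. By Lemma \ref{lem:nu}, the monodromy of $U_a$ takes values in $W'_\kappa$. The induced $W'_\kappa/W_H$-torsor extends to the generic fibre of $X_{O'}$, where it is given by $\rho$. Since $U_a$ meets the special fibre, the torsor is now defined outside finitely many closed points of the regular surface $X_{O'}$. By purity of the branch locus it extends to $X_{O'}$. So $\rho$ factors through $\pi_1(X_{\bar k},\infty)$, as claimed.

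For each remaining $\rho$, the finite morphism $\nu$ is defined over an unramified extension of $O$. The nearby cycles of the corresponding summand are supported on the special fibre of its image. These images are disjoint by Lemma \ref{lem:nu}, which proves 1.

For 2, apply $\Psi$ to the isomorphisms of Proposition \ref{prop:zero} over $F$. As $\Psi$ commutes with the finite morphism $\nu$, we obtain the stated isomorphisms over $\bar k$. They are equivariant under $\Gal(\bar F/F)$, with $\varepsilon$ a character of this group. If all the sheaves vanish, take $\varepsilon=1$. Otherwise $\varepsilon$ is unramified, because inertia acts trivially on the nearby cycles for both $G$ and $H$. The isomorphisms are then equivariant under $\Gal(\bar k/k)$, so they are defined over $k$ \cite[5.1.2]{BBD}.
\end{proof}

The decomposition theorem on the generic fibre also specializes. The perverse spectral sequence therefore degenerates, and taking stalks gives a comparison in each degree.

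\begin{corollary}\label{cor:fibres}
Under the hypotheses of Theorem \ref{thm:stab}, let $a\in\tA_H^\el(k)$. For every $i$, Frobenius has the same characteristic polynomial on
$$\rH^i(\M_{\nu(a)}\otimes\bar k,\Lambda)_\kappa\qquad\text{and}\qquad
\rH^{i-2r}(\M_{H,a}\otimes\bar k,\Lambda)_1(-r)\otimes\varepsilon .$$
\end{corollary}

\section{The case of $\mathrm{SL}(p)$}

We end with an example in which $p$ divides both $|W|$ and the order of $\kappa$. Let $p\ge3$, let $G=\mathrm{SL}(p)$, and let $L$ be a square of degree $\ge2g$. The centre $\mu_p$ is not reduced, so $\tM^\el$ is not a Deligne--Mumford stack.

Let $\kappa$ be the class of $\mathrm{diag}(1,\zeta,\dots,\zeta^{p-1})$ in $\mathrm{PGL}(p,\Lambda)$, where $\zeta$ is a primitive $p$-th root of unity. Then $W_H=1$ and $W_\kappa=\mathbb Z/p$. A datum has elliptic points only if $\rho$ is non-trivial. It then defines an Artin--Schreier cover $\pi:X_\rho\to X$, and $H$ is the torus of elements of norm one.

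The base $\A_H$ consists of the sections of $\pi^*L$ of trace zero. Its open subset $\tA_H$ consists of those which take distinct values above $\infty$. We have $\M_H=\Bun_H\times\A_H$, and $\XX$ permutes the components of $\Bun_H$ transitively. So the stable cohomology for $H$ is that of the Prym variety $B_\rho$ of the cover. For $\rho$ defined over $k$ and $a\in\tA_H(k)$, Theorem \ref{thm:stab} gives
$$\rH^i(\M_{\nu(a)}\otimes\bar k,\Lambda)_\kappa\simeq\rH^{i-2r}(B_\rho\otimes\bar k,\Lambda)(-r),
\qquad r=\tbinom p2\deg L,$$
whatever the singularities of the spectral curve.

The purity argument of \S7 is really needed here. A lift of $X$ to characteristic zero has $p^{2g}-1$ non-trivial data $\rho$. The curve $X_{\bar k}$ has only $p^\gamma-1$, where $\gamma\le g$ is its $p$-rank. The supports attached to the other data leave $\tA$ on reduction modulo $p$.

\end{document}
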